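# The Lifshitz–Slyozov law for the Becker–Döring and charge-exchange equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the excess mass of a supercritical Becker–Döring solution converges, after rescaling, to the smooth self-similar profile predicted by Lifshitz and Slyozov, with the predicted growth constant. This holds for all initial data with an exponential moment, and for a range of the standard rates that includes diffusion-limited growth in three dimensions. For the charge-exchange model of Schmautz and Zacher with a uniformly positive kernel, we prove convergence to equilibrium in all regimes. For their condensing kernel, we show that the charge lost to infinity obeys the same self-similar law.

## 1. Introduction

Schmautz and Zacher [21] introduced a charge-exchange model on $\mathbb Z$ that extends exchange-driven growth and is closely related to the Becker–Döring equations. They proved well-posedness and stability of the subcritical equilibria. They left open convergence to equilibrium and the fate of supercritical charge. The question of how the excess escapes has also remained open for the Becker–Döring equations,

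$$
\dot c_k=J_{k-1}-J_k\quad(k\ge2),\qquad \dot c_1=-J_1-\sum_{k\ge1}J_k,\qquad J_k=a_kc_1c_k-b_{k+1}c_{k+1}. \tag{BD}
$$

We use the standard rates [9, 14, 18]

$$
a_k=k^\alpha,\qquad b_k=k^\alpha(z_s+qk^{-\gamma}),\qquad z_s,q>0,\quad 0<\gamma<1.
$$

The mass $\rho=\sum kc_k$ is conserved. The critical equilibrium $\pi$, defined by $\pi_1=z_s$ and $J_k=0$, has finite mass $\rho_s$. If $\rho>\rho_s$, then $c_k(t)\to\pi_k$ for every $k$ [1, 2, 23], so the excess mass escapes to ever larger clusters. The theory of Lifshitz, Slyozov and Wagner (LSW) [12, 25] predicts that it does so with a universal profile.

### Previous results

Penrose [18] formally derived the LSW transport equation from (BD). Niethammer [14] proved that rescaled solutions with small free energy and tight data converge along subsequences to some solution of that equation; see also [19].

This does not determine the long-time behaviour. The LSW equation has a continuum of self-similar solutions, as well as solutions that approach none of them (Niethammer and Pego [15]). For the smooth profile, local stability [17] and weak global stability [8] are known for suitable data. Global stability for data with a power-law edge is treated in [5].

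Velázquez [24] and Meerson [13] argued formally that fluctuations in cluster size select the smooth profile. Rigorous work on this mechanism includes coarsening bounds for a diffusive LSW equation [4] and results for the Carr–Penrose model, whose drift is affine [6, 7]. In April 2026, Niethammer, Pohl and Velázquez [16] described selection for the LSW equation with a second-order term as expected, "even though nothing is rigorously proved".

For exchange-driven growth on $\mathbb N_0$, Schlichting [20] proved convergence to equilibrium under further assumptions on the kernel.

### New results

Throughout, $0\le\alpha\le\gamma$. Put

$$
\nu=1+\gamma-\alpha,\qquad \lambda=\frac{\gamma}{1-\alpha},\qquad \ell(t)=(\nu\lambda qt)^{1/\nu},\qquad P(x)=\lambda x+x^{\alpha-\gamma}-(1+\lambda)x^\alpha .
$$

The function $P$ is positive on $(0,1)$ and has a double zero at $1$. Define

$$
\mathcal N(x)=\mathcal N(0)\exp\Big(-\int_0^x\frac{\lambda\,ds}{P(s)}\Big)\quad(x<1),\qquad \mathcal N(x)=0\quad(x\ge1),
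$$

normalised by $\int\mathcal N=1$. The smooth LSW profile is $\Phi=-\mathcal N'$.

**Theorem 1.** Let $c$ solve (BD), with $\rho>\rho_s$ and $\sum e^{\theta k}c_k(0)<\infty$ for some $\theta>0$. Then, for every bounded continuous $\varphi$ on $[0,\infty)$,

$$
\lim_{t\to\infty}\sum_k kc_k(t)\,\varphi\Big(\frac{k}{\ell(t)}\Big)=\rho_s\varphi(0)+(\rho-\rho_s)\int_0^1x\Phi(x)\varphi(x)\,dx .
$$

Moreover, $\int_0^t(c_1-z_s)\,ds\sim(1+\lambda)q\int_0^t\ell(s)^{-\gamma}ds$.

Data consisting only of monomers are included. In the classical case $\alpha=\gamma=1/3$, we get $\ell(t)=qt/2$ and, with $R=x^{1/3}$,

$$
\mathcal N(x)=\mathcal N(0)(1-R)^{-5/3}(1+R/2)^{-4/3}e^{-R/(1-R)}.
$$

This is the Lifshitz–Slyozov distribution. The two-dimensional cases $(\alpha,\gamma)=(0,\frac12)$ and $(\frac12,\frac12)$ are also covered. The three-dimensional interface-limited case $(\frac23,\frac13)$ is not.

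The charge-exchange equation for a probability distribution $f$ on $\mathbb Z$ is

$$
\dot f_k=J_{k-1}-J_k,\qquad J_k=\sum_l\big(K(l,k)f_lf_k-K(k+1,l)f_{k+1}f_l\big). \tag{CE}
$$

It conserves the charge $Q=\sum kf_k$. We assume $0<\inf K\le\sup K<\infty$ and the conditions $(\mathcal{DB})$, $(\mathcal E)$ of [21]. Thus there is $\psi>0$ with

$$
K(k,l-1)\psi_k\psi_{l-1}=K(l,k-1)\psi_l\psi_{k-1},\qquad \lim_{k\to\pm\infty}\frac{\psi_k}{\psi_{k+1}}=\phi_\pm,\qquad\phi_-<\phi_+ .
$$

The equilibria are $f^\phi_k\propto\psi_k\phi^k$. Their charge increases strictly in $\phi$, with limits $Q_\pm$ at $\phi_\pm$. A finite limit $Q_\pm$ is the charge of $f^{\phi_\pm}$.

**Theorem 2.** Let $f$ solve (CE), with $\sum|k|f_k(0)<\infty$. Let $\pi$ be the equilibrium whose charge is the point of $[Q_-,Q_+]$ nearest to $Q$.

(a) The relative entropy $H(f(t)|\pi)$ tends to zero, so $f(t)\to\pi$ in $\ell_1$. Also, $\sum|k||f_k(t)-\pi_k|\to0$ if and only if $Q\in[Q_-,Q_+]$.

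(b) Let $K(k,l)=b_kb_{-l}(1+\sigma\mathbf 1_{\{l<0<k\}})$, where $\sigma>0$, $b_k=1+qk^{-\gamma}$ for $k\ge1$, and $b_k=1$ for $k\le0$. Suppose $Q>Q_+$ and $\sum e^{\theta|k|}f_k(0)<\infty$ for some $\theta>0$. Then, for bounded continuous $\varphi$ with $\varphi(0)=0$,

$$
\lim_{t\to\infty}\sum_{k\ge1}kf_k(t)\,\varphi\Big(\frac{k}{\ell((1+\pi_0)t)}\Big)=(Q-Q_+)\int_0^1x\Phi\varphi\,dx,
$$

where $\ell$ and $\Phi$ are taken with $\alpha=0$.

For $q=1$, the kernel in (b) is [21, Example 5.12]. The case $Q<Q_-$ follows by reflection.

### Method

We follow one cluster and study its mean excess size $W_k=\mathbb E[X-k\mid X\ge k]$. We prove that $W$ is convex and decreasing, and that its slope is small far in the tail, uniformly in time (§3). The slope estimate is the selection mechanism. It relies on the infinite support of the discrete solution, and it fails for the self-similar profiles with a power-law edge.

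Section 4 reduces general solutions to this one cluster. Its scaling limits solve the LSW equation (§5), and a Liouville theorem identifies them (§6). Section 7 treats the two nonlinear models.

The quantity $1+W'$ is Conlon's beta function [3]. The final maximum principle in §6 is inspired by the treatment of power-law edges in [5].

We write $c,C$ for positive constants, $x^\pm$ for positive and negative parts, and $O(t^{-\infty})$ for decay faster than every power. Auxiliary letters are local to each proof. Rescaling concentrations and time, we take $z_s=1$; this leaves $qt$ unchanged.

## 2. A linear theorem

Let $u:[0,\infty)\to(-1,\infty)$ be continuous. Put $A_k=(1+u)k^\alpha$ and $b_k=k^\alpha(1+qk^{-\gamma})$. Let $c_k(t)>0$, $k\ge1$, be continuous and satisfy

$$
\dot c_k=A_{k-1}c_{k-1}-(A_k+b_k)c_k+b_{k+1}c_{k+1}\qquad(k\ge2). \tag{2.1}
$$

Assume that, for some $\varepsilon,\theta,m>0$:

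- **(H1)** $u=O(t^{-\varepsilon})$. If $\alpha>0$, then also $u\ge0$ for large $t$.
- **(H2)** $\sup_t\sum kc_k<\infty$, and $\sum e^{\theta k}c_k(t)<\infty$ for each $t$.
- **(H3)** $\lim_{R\to\infty}\limsup_{t\to\infty}\big|\sum_{k>R}kc_k(t)-m\big|=0$.

**Theorem 3.** For bounded continuous $\varphi$ with $\varphi(0)=0$,

$$
\sum_k kc_k(t)\varphi(k/\ell(t))\to m\int x\Phi\varphi\,dx,\qquad\text{and}\qquad \int_0^tu\sim(1+\lambda)q\int_0^t\ell^{-\gamma}.
$$

The proof occupies §§2–6. We use the following maximum principle.

**Lemma 2.1.** On a compact time interval, let $y_k$, $k\ge j$, be $C^1$ and initially nonnegative, with $|y_k|\le C^k$ and $y_j\ge0$. Suppose that, for $k>j$,

$$
\dot y_k\ge-Ck^\alpha(y_{k-1}^-+y_k^-+y_{k+1}^-)\qquad\text{whenever }y_k<0.
$$

Then all $y_k$ are nonnegative.

*Proof.* We have $y_k^-(t)\le Ck^\alpha\int^t(y_{k-1}^-+y_k^-+y_{k+1}^-)$. Iterating $n$ times gives $y_k^-\le C^{k+n}(k+n)^{\alpha n}/n!$. This tends to zero because $\alpha<1$. ∎

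Fix a large $k_0$, depending only on $\alpha,\gamma,q$, and then a large $t_0$. Let $\mathsf P_{s,t}$ be the transition matrix of the chain with birth rates $A_k$ and death rates $b_k$, killed on reaching $k_0$. Write $\mathcal L$ for its generator. Since $\mathcal Lk^p\le C_pk^{p-1+\alpha}$ for $p\ge1$,

$$
\sum_kk^p\,\mathsf P_{s,t}(j,k)\le C_p\big(j+t^{1/(1-\alpha)}\big)^p. \tag{2.2}
$$

A *killed solution* solves (2.1) for $k>k_0$ and vanishes at $k_0$. Our reference solution is

$$
g(t)=\mathsf P_{t_0,t}(k_0+1,\cdot).
$$

## 3. The shape of the reference solution

For a positive killed solution $g$ with finite moments, and $k\ge k_0$, define

$$
N_k=\sum_{j\ge k}g_j,\quad M_k=\sum_{j>k}N_j,\quad W_k=\frac{M_k}{N_k},\quad \kappa_k=W_k-W_{k+1},\quad\beta_k=1-\kappa_k .
$$

Then

$$
r_k:=\frac{N_{k+1}}{N_k}=\frac{W_k}{1+W_{k+1}},\qquad \frac{M_{k+1}}{M_k}=\frac{W_{k+1}}{1+W_{k+1}},\qquad \beta_k=\frac{M_kg_k}{N_kN_{k+1}}. \tag{3.1}
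$$

In particular, $\kappa_k\le1=\kappa_{k_0}$.

Write $\Delta x_k=x_{k+1}-2x_k+x_{k-1}$. The drift is $v_k=A_k-b_k=uk^\alpha-qk^{\alpha-\gamma}$; put $v_k'=v_{k+1}-v_k$. For $t\ge t_0$, (H1) and $\alpha\le\gamma$ give

$$
0\le-\Delta v_{k+1}\le2v_k'/k,\qquad |\Delta v_k|\text{ is nonincreasing in }k. \tag{3.2}
$$

Set

$$
\bar v_k=\frac1{N_k}\sum_{j\ge k}v_jg_j,\qquad \Gamma_k=\frac1{M_k}\sum_{j>k}v'_{j-1}N_j,\qquad s_k=v_k'-\Gamma_k=\sum_{j>k}|\Delta v_j|\frac{M_j}{M_k}.
$$

Summation by parts gives $\bar v_{k+1}-\bar v_k=\beta_k\Gamma_k$.

For $k>k_0$ we have $\dot N_k=A_{k-1}g_{k-1}-b_kg_k$ and $\dot M_k=A_kg_k+\sum_{j>k}v_jg_j$. Hence

$$
\frac{\dot M_k}{M_k}=\Gamma_k+\frac{A_k}{W_k}-\frac{b_k}{1+W_{k+1}},\qquad \dot W_k=\bar v_k+F_k(W), \tag{3.3}
$$

where

$$
\begin{aligned}
F_k(W)&=b_k(1+W_k)\Big(1-\frac{W_k}{1+W_{k+1}}\Big)-A_{k-1}W_k\Big(\frac{1+W_k}{W_{k-1}}-1\Big)\\
&=b_k(1-r_k\kappa_k)-A_{k-1}(1-\kappa_{k-1}/r_{k-1}).
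\end{aligned}
$$

Taking differences,

$$
\dot\kappa_k=s_k+|\Delta A_k|+\Gamma_k\kappa_k+b_{k+1}r_{k+1}\kappa_{k+1}-b_kr_k\kappa_k+A_{k-1}\frac{\kappa_{k-1}}{r_{k-1}}-A_k\frac{\kappa_k}{r_k}. \tag{3.4}
$$

**Proposition 3.1.** For $t>t_0$, the reference solution satisfies $\kappa_k\ge\kappa_{k+1}\ge0$ for all $k\ge k_0$.

*Proof.* It suffices to treat the data $g_k(t_0)=\vartheta_0^{k-k_0-1}$, $k>k_0$, and then let $\vartheta_0\downarrow0$ using (2.2). For these data $\kappa_k(t_0)=0$ when $k>k_0$. We work on a compact time interval.

*Step 1: $r_k$ is bounded below.* For $y_k=N_{k+1}-\vartheta(t)N_k$,

$$
\begin{aligned}
\dot y_k={}&A_{k-1}y_{k-1}+b_{k+1}y_{k+1}-\big(A_k+(1-\vartheta)b_{k+1}+\vartheta b_k\big)y_k\\
&+N_k\big[(1-\vartheta)\big(A_k-A_{k-1}-\vartheta(b_{k+1}-b_k)\big)-\dot\vartheta\big].
\end{aligned}
$$

The bracket is nonnegative if $\vartheta=\vartheta_0e^{-C(t-t_0)}$ with $C$ large. Lemma 2.1 gives $W_k\ge r_k\ge\vartheta$. It follows that $N_k\ge C^{-k}$, and so $|\kappa_k|\le C^k$.

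*Step 2: $\kappa_k\ge0$.* Apply Lemma 2.1 to (3.4). Thus $W$ is nonincreasing, and hence bounded. By (3.1) and (3.2), $s_k$ is nonincreasing in $k$.

*Step 3: $e_k:=\kappa_k-\kappa_{k+1}\ge0$.* This holds at $k=k_0$. Suppose $k>k_0$ and $e_k<0$. Write $\kappa=\kappa_k$, $\beta=\beta_k$ and $\hat W_j=W_k-(j-k)\kappa$. We have $\dot e_k=\Delta\bar v_{k+1}+\Delta F_{k+1}(W)$, and

$$
\Delta\bar v_{k+1}=\beta(\Gamma_{k+1}-\Gamma_k)+e_k\Gamma_{k+1}\ge\beta\Delta v_{k+1}-Ce_k^- .
$$

At the indices $k-1,\dots,k+3$, the values of $W-\hat W$ are $e_{k-1},\,0,\,0,\,e_k,\,2e_k+e_{k+1}$. The function $\Delta F_{k+1}$ is increasing in $W_{k-1}$ and $W_{k+3}$. Its denominators are at least $\vartheta$ at both $W$ and $\hat W$, since $1+\hat W_{k+3}\ge\hat W_{k+2}\ge W_{k+2}$. Consequently,

$$
\Delta F_{k+1}(W)\ge\Delta F_{k+1}(\hat W)-Ck^\alpha(e_{k-1}^-+e_k^-+e_{k+1}^-).
$$

On the affine sequence,

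$$
F_j(\hat W)=\beta\Big(b_j-A_{j-1}+\frac{\kappa b_j}{1+\hat W_{j+1}}+\frac{\kappa A_{j-1}}{\hat W_{j-1}}\Big).
$$

Therefore

$$
\beta\Delta v_{k+1}+\Delta F_{k+1}(\hat W)=\beta\,(\Delta A_{k+1}-\Delta A_k+T_A+T_b). \tag{3.5}
$$

Here $T_A=T_b=0$ if $\kappa=0$. Otherwise, for $(x,j)=(A,k)$ or $(b,k+1)$, there is $D>1$ such that

$$
T_x=\frac{x_{j+1}}{D-1}-\frac{2x_j}{D}+\frac{x_{j-1}}{D+1}\ge\frac{\Delta x_j}{D}+\frac{x_{j+1}-x_{j-1}}{D^2}+\frac{x_{j+1}}{D^3}.
$$

If $\alpha=0$, then $A$ is constant in $k$ and $T_A\ge0$. Also $T_b\ge0$, because $(b_{j+1}-b_{j-1})^2\le4b_{j+1}\Delta b_j$ for large $j$.

If $\alpha>0$, minimising the first two terms over $D$ gives

$$
T_x\ge-\frac{(\Delta x_j)^2}{4(x_{j+1}-x_{j-1})}\ge-(1+u)\Big(\frac{\alpha(1-\alpha)^2}{8}+o(1)\Big)k^{\alpha-3}
$$

as $k\to\infty$, uniformly in $u\ge0$. On the other hand,

$$
\Delta A_{k+1}-\Delta A_k\sim(1+u)\alpha(1-\alpha)(2-\alpha)k^{\alpha-3}.
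$$

In both cases (3.5) is nonnegative for large $k_0$. Lemma 2.1 completes the proof. ∎

Since $\sum_kM_k\le W_{k_0}\sum_kN_k$, the proposition implies

$$
\Big(\sum g_k\Big)\Big(\sum k^2g_k\Big)\le C\Big(\sum kg_k\Big)^2. \tag{3.6}
$$

**Proposition 3.2 (selection estimate).** Suppose $\inf_tM_{k_0}(t)>0$. For each $\delta\in(0,1)$ there is $G$ such that

$$
\kappa_k(t)<\delta+GM_k(t)^{\delta/2}\qquad(k\ge k_0,\ t\ge t_0+1).
$$

*Proof.* Put $\eta=\delta/2$ and $B_k=\delta+GM_k^\eta$. Convexity gives $\kappa_k\le W_{k_0}/(k-k_0)$, so only finitely many $k$ matter on a bounded time interval. Choose $G$ so large that the inequality holds at time $t_0+1$, and that $B_k>1$ whenever $M_k\ge M_{k_0}/2$.

Suppose that equality first occurs at $(k,t)$. Write

$$
\kappa=\kappa_k,\quad\beta=\beta_k,\quad w=W_k,\quad V=1+W_{k+1}=w+\beta,\quad e=\eta GM_k^\eta .
$$

Then $e\le\eta\kappa\le\kappa^2/2$.

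For $j<k$ we have $\kappa_j\ge\delta$. Bernoulli's inequality gives

$$
W_j/W_{j+1}\ge(1+1/W_{j+1})^\delta=(M_j/M_{j+1})^\delta .
$$

Thus $w\le W_{k_0}(M_k/M_{k_0})^\delta$. Also $V\le2w/\delta$, because $w\ge\kappa\ge\delta$. Finally $k\ge W_{k_0}/2$, because $M_{k_0}/2\le M_{k_0}-M_k\le kN_{k_0}$. For $G$ sufficiently large, independently of $(k,t)$, these estimates give

$$
e>4V/k. \tag{3.7}
$$

By (3.1) and concavity of $x^\eta$,

$$
\kappa_{k+1}\le B_{k+1}\le\kappa-e/V,\qquad \kappa_{k-1}\le B_{k-1}\le\kappa+e/w .
$$

Proposition 3.1 gives $r_{k+1}\le1-\beta/(V-\kappa)$ and $1/r_{k-1}\le1+\beta/(w+\kappa)$. Since $r_k=1-\beta/V$ and $1/r_k=1+\beta/w$,

$$
r_{k+1}\kappa_{k+1}\le r_k\kappa-\frac eV-\frac{\beta(\kappa^2-e)}{V(V-\kappa)},\qquad
\frac{\kappa_{k-1}}{r_{k-1}}\le\frac{\kappa}{r_k}+\frac ew-\frac{\beta(\kappa^2-e)}{w(w+\kappa)} .
$$

Put $A'=A_k-A_{k-1}$ and $b'=b_{k+1}-b_k$, so that $\Gamma_k+s_k+|\Delta A_k|=A'-b'$. Substitution in (3.3) and (3.4) yields

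$$
\dot\kappa_k-\dot B_k\le\beta(s_k+|\Delta A_k|)-e\Gamma_k-(\beta\kappa+e)\Big(\frac{b'}V+\frac{A'}w\Big)-\frac{\beta\kappa^2}{2V^2}.
$$

By (3.1) and (3.2), $s_k\le2v_k'(V-1)/k$. Hence $\beta s_k-e\Gamma_k\le v_k'\big(4(V-1)/k-e\big)$.

If $\alpha>0$, then $b'\ge0$, $A'>0$ and $|\Delta A_k|\le2A'/k$. By (3.7),

$$
\dot\kappa_k-\dot B_k\le v_k'(4V/k-e)+A'(2/k-e/V)<0.
$$

If $\alpha=0$, then $A'=0$ and $0<v_k'=-b'\le1/k$. By (3.7) and $e\le\kappa$,

$$
\dot\kappa_k-\dot B_k\le v_k'(V-1)\Big(\frac4k-\frac eV\Big)+\frac{\beta\kappa}{V}\Big(v_k'-\frac{\kappa}{2V}\Big)<0.
$$

Either inequality contradicts first contact. ∎

## 4. Reduction to the reference solution

In this section all sequences are indexed by $k>k_0$. Write $|y|_p=\sum k^p|y_k|$ and $g^s(t)=\mathsf P_{s,t}(k_0+1,\cdot)$. Bounded solutions are unique by Lemma 2.1, so

$$
c(t)=c^{\rm old}(t)+\int_{t_0}^t\iota(s)g^s(t)\,ds,\qquad c^{\rm old}(t)=c(t_0)\mathsf P_{t_0,t},
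$$

where $\iota=A_{k_0}c_{k_0}$ is bounded.

**Lemma 4.1.** For $p=0,2$ and all $t\ge t_0$, we have $|c^{\rm old}(t)|_p\le C|g(t)|_p$.

*Proof.* Let $\varepsilon_0=0$ if $\alpha>0$, and $\varepsilon_0=1-e^{-\theta/2}$ if $\alpha=0$. We take $t_0$ so large that $u\ge-\varepsilon_0$ thereafter. Define

$$
S_{k_0}=0,\qquad S_{k+1}-S_k=d_k=\prod_{k_0<j\le k}\frac{1+qj^{-\gamma}}{1-\varepsilon_0}.
$$

Then $S_k\le Ce^{\theta k}$ and $\mathcal LS=VS$, where $V_k=(u+\varepsilon_0)k^\alpha d_k/S_k$.

We claim that $V_k$ is nonincreasing in $k$. For $\alpha=0$, this follows because $S_k/d_k=\sum_{i=1}^{k-k_0}d_{k-i}/d_k$ and each term increases with $k$. For $\varepsilon_0=0$, the numbers $\eta_k=S_k/(k^\gamma d_k)$ satisfy

$$
\eta_{k_0}=0,\qquad\eta_{k+1}=\frac{k^\gamma\eta_k+1}{(k+1)^\gamma+q}.
$$

So $\eta_{k+1}$ is a weighted average of $\eta_k$ and the increasing quantity $((k+1)^\gamma-k^\gamma+q)^{-1}$. By induction, $\eta_k$ increases and is at most $1/q$. The claim follows since $\alpha\le\gamma$. Increasing $\varepsilon_0$ decreases $S_k/d_k$, so in both cases $S_{k+1}/S_k\ge1+qk^{-\gamma}$.

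Thus $k^p/S_k$ is eventually decreasing. Choose a sequence $\varphi_k\asymp k^p$ with $\varphi/S$ nonincreasing. The function $w(s)=(\mathsf P_{s,t}\varphi)/S$ satisfies

$$
-\partial_sw_k=A_k\frac{S_{k+1}}{S_k}(w_{k+1}-w_k)+b_k\frac{S_{k-1}}{S_k}(w_{k-1}-w_k)+V_kw_k .
$$

The second coefficient vanishes at $k_0+1$. Apply Lemma 2.1 backwards in time to $w_k-w_{k+1}$, whose equation has the source $(V_k-V_{k+1})w_{k+1}\ge0$. We find that $w(t_0)$ is nonincreasing. Hence $(\mathsf P_{t_0,t}\varphi)_j\le S_j(\mathsf P_{t_0,t}\varphi)_{k_0+1}$. Sum against $c_j(t_0)$ and use (H2). ∎

Put $\bar A_k=k^\alpha(1+\frac q2k^{-\gamma})$. There is an increasing sequence $\chi$, with $\chi_1=0$ and $\chi_k\le Ck^4$, such that

$$
\bar A_k(\chi_{k+1}-\chi_k)-b_k(\chi_k-\chi_{k-1})\le-k^2\qquad(k\ge2). \tag{4.1}
$$

Indeed, take $\chi_{k+1}-\chi_k=k^3$ for large $k$, and choose the remaining increments by downward recursion.

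**Lemma 4.2.** As $t\to\infty$, $|g^{t/2}(t)|_0=O(t^{-\infty})$ and $\int_{t/2}^t|g^s(t)|_2\,ds=O(1)$.

*Proof.* We may assume $\varepsilon\le1/8$. Put $K=\lfloor t^\varepsilon\rfloor$. For large $t$, we have $A_k\le\bar A_k$ on $[t/2,t]$ for all $k\le K$.

Let $Y$ be the homogeneous killed chain with rates $\bar A_k,b_k$, started at $k_0+1$. It can be coupled to dominate our chain until $Y$ reaches $K$. By the gambler's ruin formula, this happens with probability at most $Ce^{-cK^{1-\gamma}}$. By (2.2) and Cauchy–Schwarz, that event contributes $O(t^{-\infty})$ to both quantities.

By (4.1), $\mathbb E_k\int_0^{\rm death}Y_r^2\,dr\le\chi_k$. This proves the second assertion. It also bounds the expected lifetime from any $k\le K$ by $Ct^{1/2}$. By the Markov property, $Y$ survives below $K$ for time $t/2$ with probability at most $Ce^{-ct^{1/2}}$. ∎

**Proposition 4.3.** There is $\Lambda>0$ such that $c=\Lambda g+R^1+R^2$, with $|R^1(t)|_1\to0$ and $|R^2(t)|_2=O(1)$. Moreover, $|g|_0\to0$ and $\Lambda|g|_1\to m$.

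*Proof.* Let $R^2=\int_{t/2}^t\iota(s)g^s(t)\,ds$ and $y=c-R^2$.

For $i<j$ and $k<l$ we have $\mathsf P(i,k)\mathsf P(j,l)\ge\mathsf P(i,l)\mathsf P(j,k)$. This is the Karlin–McGregor inequality [11], obtained by exchanging two independent paths at their first meeting. Hence $c_k^{\rm old}/g_k$ is nondecreasing in $k$, and $g^s_k/g_k$ is nonincreasing in $k$.

Let $x$ be $c^{\rm old}$, or $g^s$ with $s>t_0$, and put $\varrho=x_{k_0+1}/g_{k_0+1}$. In the first case $\varrho=\inf_kx_k/g_k$, which is nondecreasing in time. In the second case $\varrho=\sup_kx_k/g_k$, which is nonincreasing in time.

Both $x$ and $g$ are bounded by multiples of $c$, so they have bounded first moments. Each of their components tends to zero, because a chain at a fixed site is killed within unit time with probability bounded below. Thus $|x|_0\to0$ and $|g|_0\to0$, and

$$
\frac{|x(t)|_0}{|g(t)|_0}=\frac{\int_t^\infty\varrho\,g_{k_0+1}}{\int_t^\infty g_{k_0+1}}.
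$$

This ratio has the same monotonicity and the same limit $\Lambda_x$ as $\varrho$. The limit is finite; for $c^{\rm old}$ this is Lemma 4.1. Since $x-\varrho g$ has one sign,

$$
|x-\Lambda_xg|_0=o(|g|_0). \tag{4.2}
$$

Next we show that $\omega(s)=|g^s(2s)|_0/|g(2s)|_0$ is integrable. By (H3) and Lemma 4.2, $|y|_1\ge m/2$ for large $t$. By (2.2) and Cauchy–Schwarz, $|y|_0\ge t^{-C}$. Put $I(t)=1+\int_{t_0}^{t/2}\omega$. Lemma 4.1 and monotonicity give $|y|_0\le CI|g|_0$. Therefore

$$
\dot I=\frac{|g^{t/2}(t)|_0}{2|g(t)|_0}\le CI\,\frac{|g^{t/2}(t)|_0}{|y(t)|_0}=O(t^{-\infty})\,I,
$$

and $I$ is bounded.

Dominated convergence in (4.2) now gives $|y-\Lambda g|_0=o(|g|_0)$, where

$$
\Lambda=\Lambda_{c^{\rm old}}+\int_{t_0}^\infty\iota(s)\Lambda_{g^s}\,ds\ \ge\ c_{k_0+1}(t_0)>0.
$$

Since $g_k^s/g_k$ is nonincreasing, $|g^s|_2/|g|_2\le|g^s|_0/|g|_0$. Together with Lemma 4.1, this gives $|y|_2\le C|g|_2$. By Cauchy–Schwarz and (3.6), $|y-\Lambda g|_1=o(|g|_1)=o(1)$. Finally, (H3) gives $\Lambda|g|_1\to m$. ∎

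## 5. Scaling limits

Multiply $g$ by a constant so that $M_{k_0}(t)\to1$. Put $L(t)=1/N_{k_0}(t)$, which increases continuously to infinity. Proposition 3.2 now applies.

Choose $\mu>0$ so that $2\mu<\inf M_{k_0}$, and $\kappa_k\le1/2$ whenever $M_k\le2\mu$. The sequence $N_kN_{k+1}/M_k$ has consecutive ratios $W_k/(1+W_{k+2})$. It is therefore nonincreasing from the first index with $M_k\le2\mu$. For large $t$, that index still has $M_k\ge\mu$. Using (3.1), we obtain

$$
g_k\le\frac{N_kN_{k+1}}{M_k}\le\frac{C}{L^2},\qquad M_k\le Ce^{-ck/L}. \tag{5.1}
$$

**Definition.** Let $N(x,t)\ge0$, $x\ge0$, be continuous, and Lipschitz and nonincreasing in $x$, with $\int_0^\infty N\,dx=1$. Write $L=1/N(0,t)$, $M=\int_x^\infty N$ and $f=-\partial_xN$. We call $N$ *admissible* if the following hold.

- **(A1)** On $\{N>0\}$, the function $W=M/N$ is convex and nonincreasing in $x$. Moreover, $\kappa=-\partial_xW$ (right derivative) tends to zero as $M\to0$, uniformly in $t$.
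- **(A2)** $f=(1-\kappa)N^2/M$ and $N^2\le CL^{-2}M$.
- **(A3)** $N$ is constant along solutions of
$$
\dot x=x^\alpha\big(w(t)-qx^{-\gamma}\big),\qquad w=q\,\frac{\int x^{\alpha-\gamma}f\,dx}{\int x^\alpha f\,dx}.
$$

Condition (A3) is the LSW equation. Condition (A1) gives $W\le L$ and hence $M\le e^{-x/L}$. With (A2), it follows that $w$ is continuous and $w\le CL^{-\gamma}$.

Given $t_j,\ell_j\to\infty$, define

$$
N^j\Big(\frac{k-k_0}{\ell_j},s\Big)=\ell_jN_k(t_j+\ell_j^\nu s),\qquad U_j(s)=\ell_j^{\alpha-1}\int_{t_j}^{t_j+\ell_j^\nu s}u\,dt,
$$

with linear interpolation in the first variable of $N^j$.

**Lemma 5.1.** On uniformly bounded $s$-intervals where $L\asymp\ell_j$, the functions $N^j$ are asymptotically equicontinuous in $(x,s)$. On a fixed such interval containing $0$, a subsequence of $N^j$ converges uniformly to an admissible $N$, and $U_j\to\int_0^sw$.

*Proof.* We have

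$$
\dot M_{k_0}=u\sum k^\alpha g_k-q\sum k^{\alpha-\gamma}g_k .
$$

From (5.1) and $\sum g_k=1/L$ we get $\sum k^\alpha g_k\ge cL^{\alpha-1}$ and $\sum k^{\alpha-\gamma}g_k\le CL^{-\nu}$. Consequently,

$$
|U_j(s)-U_j(s')|\le C|s-s'|+o(1). \tag{5.2}
$$

For $\alpha>0$, this follows by integrating and using $u\ge0$. For $\alpha=0$, write $u=L\dot M_{k_0}+O(L^{-\gamma})$. Integration by parts gives $\int L\,d(M_{k_0}-1)=o(\ell_j)$, because $L$ is monotone.

Let $\mu^j_s=\ell_j\sum g_k\delta_{k/\ell_j}$, $\xi=x^{1-\alpha}/(1-\alpha)$ and $\varphi\in C_c^\infty(0,\infty)$. For $s$ near a given $s_0$, put $\tilde\xi=\xi-U_j(s)+U_j(s_0)$. Taylor's formula gives

$$
\frac d{ds}\int\varphi(\tilde\xi)\,d\mu_s^j=-q\int x^{-\gamma}\varphi'(\tilde\xi)\,d\mu_s^j+O(\ell_j^{\gamma-1}). \tag{5.3}
$$

By (5.1), the $N^j$ are uniformly Lipschitz in $x$ and have uniform exponential tails. Together with (5.2) and (5.3), this proves asymptotic equicontinuity.

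Pass to a subsequence with $N^j\to N$ and $U_j\to U$, where $U$ is Lipschitz. The mass identity, (A1) and (A2) follow from (5.1) and Propositions 3.1 and 3.2. By (5.3),

$$
\partial_sf+\partial_x\big(x^\alpha(U'-qx^{-\gamma})f\big)=0\qquad\text{on }x>0 .
$$

Testing with cutoffs of $x$ and using conservation of mass gives $U'=w$. Integrating from $x$ to infinity shows that $N$ is a locally Lipschitz solution of the corresponding transport equation. This proves (A3). ∎

**Lemma 5.2.** The reference solution satisfies $L(t)\asymp t^{1/\nu}$.

*Proof.* Let $T(t)L(t)^\nu$ be the time that $L$ needs to double, starting from time $t$. Equicontinuity gives $\liminf T>0$.

If $T(t_j)\to\infty$, Lemma 5.1 produces an admissible solution on $[0,\infty)$ with $1\le L\le2$. Take characteristics $x_1<x_2$ on which $N=1/4$ and $N=1/8$. They stay in $[c,8]$, because $f\le C$ and $xN\le1$. But

$$
\frac d{ds}(x_2^{1-\alpha}-x_1^{1-\alpha})=(1-\alpha)q(x_1^{-\gamma}-x_2^{-\gamma}),
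$$

so they separate exponentially, a contradiction. Thus $T\asymp1$. Summing the successive doubling times proves the lemma. ∎

## 6. A Liouville theorem for the LSW equation

**Theorem 6.1.** Let $N$ be admissible for $0<t<\infty$, with $L(t)\asymp t^{1/\nu}$. Then

$$
N(x,t)=\ell(t)^{-1}\mathcal N(x/\ell(t)),\qquad w(t)=(1+\lambda)q\,\ell(t)^{-\gamma}.
$$

*Proof. Step 1: coordinates at the edge of the support.* The velocity is negative near $x=0$, so backward characteristics exist for all positive times. Along them, $\frac d{dt}x^{1-\alpha}\le w$, and $\int_0^tw\le Ct^{(1-\alpha)/\nu}$.

If $x>C't^{1/\nu}$ with $C'$ large, the backward characteristic through $(x,t)$ therefore stays away from $0$. On it, $N\le CL^{-1}e^{-c/L}\to0$ as time tends to zero. Hence $N(x,t)=0$.

So the edge $x_*(t)=\sup\{x:N(x,t)>0\}$ satisfies $L\le x_*\le CL$. It is a characteristic, because the flow preserves $N$. Introduce

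$$
d\tau=(1-\alpha)q\,x_*^{-\nu}dt,\qquad y=\frac1{1-(x/x_*)^{1-\alpha}},\qquad \zeta=\frac{wx_*^\gamma}{q}-(1+\lambda).
$$

The time $\tau$ ranges over $\mathbb R$, and $y$ ranges over $[1,\infty)$. The characteristics become

$$
\frac{dy}{d\tau}=\zeta y-h(y),\qquad h(y)=y^2\Big((1-1/y)^{-\lambda}-1-\frac\lambda y\Big)=\sum_{j\ge2}\binom{\lambda+j-1}{j}y^{2-j}.
$$

The coefficients are positive. Thus $h$ is convex and decreases from $\infty$ to $h_\infty=\lambda(\lambda+1)/2$. Also $-yh'/h$ is decreasing, since it is the mean of $j-2$ when the terms of the series are used as weights.

Put $\Sigma(y,\tau)=-\log(LN)$ and $p=\partial_y\Sigma=\frac{1-\kappa}{W}\frac{\partial x}{\partial y}$. Along a characteristic,

$$
p(y(\tau),\tau)=p(y(s),s)\exp\int_s^\tau\big(h'(y)-\zeta\big). \tag{6.1}
$$

The function $L$ is nondecreasing by (A3). Backwards along a characteristic, $\Sigma$ therefore increases to infinity, and $M\le LN\to0$. Hence $\kappa\to0$. In particular, (6.1) shows that $p>0$ for $y>1$.

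*Step 2: the slope is asymptotically constant in the past.* Take two characteristics $x_1<x_2$ inside the support, and use subscripts for values along them. As $s\to-\infty$,

$$
\log\frac{W_1}{W_2}=\int_{x_1}^{x_2}\frac\kappa W\,dx\le\frac{\kappa_1}{1-\kappa_1}\log\frac{N_1}{N_2}\to0 .
$$

Since $W$ is convex and vanishes at $x_*$, we have $W_2/W_1\le(x_*-x_2)/(x_*-x_1)\le1$. The middle ratio thus tends to $1$. Also $x_1\ge cx_*$ once $\Sigma_1\ge1$, by (A2). It follows that $x_2/x_1$, $y_2/y_1$ and $p_2/p_1$ all tend to $1$. By (6.1),

$$
\log\frac{p(y_2,\tau)}{p(y_1,\tau)}=\int_{-\infty}^\tau\big(h'(y_2(s))-h'(y_1(s))\big)\,ds\ge0. \tag{6.2}
$$

So $\Sigma$ is convex in $y$.

*Step 3: the slope at the edge is finite.* Define $\bar y(\tau)$ by $\Sigma(\bar y,\tau)=1$. At this point (A2) gives $x\ge cL$ and $x_*-x\ge W\ge cL$. Hence

$$
1+c\le\bar y\le C,\qquad c\le p(\bar y,\tau)\le C,
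$$

where the lower bound on $p$ uses convexity.

If $y_1\ge\bar y(\tau)$, its backward characteristic has $\Sigma\ge1$ and so stays in $[1+c,\infty)$. There, $y^2h''/(h-yh')\le C/y$. Cauchy's mean value theorem gives

$$
h'(y_2)-h'(y_1)\le\frac C{y_1}\Big(\frac{h(y_1)}{y_1}-\frac{h(y_2)}{y_2}\Big)=\frac C{y_1}\,\frac d{ds}\log\frac{y_2}{y_1}.
$$

Substituting in (6.2), we get, for $y_2>y_1\ge\bar y(\tau)$,

$$
0\le\log\frac{p(y_2,\tau)}{p(y_1,\tau)}\le\frac{C\log(y_2/y_1)}{\inf_{s\le\tau}y_1(s)}. \tag{6.3}
$$

This first implies $cy\le\Sigma\le Cy^C$ for $y\ge\bar y$, uniformly in $\tau$. Since $\Sigma$ increases backwards, it follows that $y_1(s)\ge cy_1^{\,c}$ for all $s\le\tau$. Applying (6.3) again gives

$$
0\le\log\big(p(2y,\tau)/p(y,\tau)\big)\le Cy^{-c}.
$$

Consequently, $a(\tau)=\lim_{y\to\infty}p(y,\tau)$ exists uniformly in $\tau$, and $c\le a\le C$.

Letting $y\to\infty$ in (6.1) shows that $a'=-\zeta a$. Along a backward characteristic, $\Sigma\to\infty$ and hence $y(s)\to\infty$. Letting $s\to-\infty$ in (6.1) therefore gives

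$$
p(y,\tau)=a(\tau)\exp\int_{-\infty}^\tau h'(y(s))\,ds. \tag{6.4}
$$

*Step 4: a maximum principle for $a$.* Let $a_-=\inf a$ and $a_+=\sup a$. Along a characteristic, $Y=ay$ satisfies $(\log Y)'=-h(y)/y$. Thus

$$
-\int_{-\infty}^\tau h'(y(s))\,ds=\int_{a(\tau)y}^\infty\Big(\frac{-yh'}{h}\Big)\Big(\frac{Y}{a(s(Y))}\Big)\frac{dY}{Y}.
$$

Because $-yh'/h$ is decreasing, replacing $a(s(Y))$ by $a_\pm$ bounds this integral. With $1/h=0$ on $(0,1]$, (6.4) becomes

$$
\frac{a(\tau)h_\infty}{h(a(\tau)y/a_+)}\le p(y,\tau)\le\frac{a(\tau)h_\infty}{h(a(\tau)y/a_-)}. \tag{6.5}
$$

Let $X=x/x_*$, where $x$ has probability density $Lf$. The density of $X$ is uniformly bounded, and

$$
1+\lambda+\zeta=\mathcal U(X):=\frac{\mathbb EX^{\alpha-\gamma}}{\mathbb EX^\alpha}.
$$

Since $\alpha\le\gamma$, the functional $\mathcal U$ is nonincreasing in the stochastic order.

For $\vartheta>0$, let $X_\vartheta$ have tail $(\mathcal N/\mathcal N(0))^\vartheta$. Its hazard rate is $\vartheta\lambda/P$, so $\mathbb EP(X_\vartheta)=\vartheta\lambda\,\mathbb EX_\vartheta$. Equivalently,

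$$
\mathcal U(X_\vartheta)-(1+\lambda)=(\vartheta-1)\lambda\,\frac{\mathbb EX_\vartheta}{\mathbb EX_\vartheta^\alpha}. \tag{6.6}
$$

Note that $\int_1^ydy'/h(y')=(1-\alpha)\int_0^{x/x_*}ds/P(s)$, and put $\vartheta_\pm=(1-\alpha)h_\infty a_\pm/\lambda$.

As $a$ is bounded and $C^1$ on $\mathbb R$, there are times along which $a\to a_+$ and $a'\to0$. Along them $\zeta\to0$. By the density bound, any weak limit of $X$ has $\mathcal U=1+\lambda$. By (6.5), this limit is stochastically smaller than $X_{\vartheta_+}$. Hence (6.6) gives $\vartheta_+\le1$. The same argument at $a_-$ gives $\vartheta_-\ge1$.

Thus $\vartheta_-=\vartheta_+=1$, $a$ is constant, and $\zeta=0$. By (6.5) and $\int N=1$, we have $N=x_*^{-1}\mathcal N(x/x_*)$. Finally, $\dot x_*=\lambda qx_*^{\alpha-\gamma}$ and $x_*(0+)=0$ give $x_*=\ell$. ∎

**Proof of Theorem 3.** Take any $t_j\to\infty$ and let $\ell_j=t_j^{1/\nu}$. By Lemmas 5.1 and 5.2, a subsequence of the rescaled reference solutions converges for all $1+s>0$. The limit satisfies the hypotheses of Theorem 6.1 in the time variable $1+s$. It is therefore unique.

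Using the exponential tails in (5.1), we conclude that

$$
\sum kg_k(t)\varphi(k/\ell(t))\to\int x\Phi\varphi\,dx,\qquad \int_t^{2t}u\sim(1+\lambda)q\int_t^{2t}\ell^{-\gamma}.
$$

Proposition 4.3 transfers the first limit to $c$. The term $R^2$ contributes nothing, because its second moment is bounded and $\varphi(0)=0$. Dyadic summation gives the assertion about $\int_0^tu$. ∎

## 7. The nonlinear equations

Put $\Psi(x)=x\log x-x+1$ and $F=\sum\pi_k\Psi(c_k/\pi_k)$, where $c=f$ for (CE). We use the following known facts.

In both models, solutions are global and are positive for $t>0$. They satisfy $F(t)+\int_s^tD\le F(s)$. Here $D$ is, up to a constant factor, the sum over all reactions of $(j-j')\log(j/j')$, where $j,j'$ are the forward and backward rates. For (BD), see [1, §4]. For (CE), see [21, Proposition 3.2 and Corollary 6.10]. For (CE), also $\sup_t\sum|k|f_k<\infty$ [21, Corollary 6.11].

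We will use $(j-j')\log(j/j')\ge4(\sqrt j-\sqrt{j'})^2$. Comparison with an instantaneous equilibrium, as below, goes back to [10, 14]. Scholten [22] similarly balances dissipation against the time that mass needs to escape.

### 7.1 Proof of Theorem 2(a)

Let $z=f_1\pi_0/(f_0\pi_1)$. The reactions between the pairs $(1,k)$ and $(0,k+1)$ give

$$
D\ge cf_0\sum_k\Big(\sqrt{f_{k+1}}-\sqrt{z\pi_{k+1}f_k/\pi_k}\Big)^2. \tag{7.1}
$$

Since $\int D<\infty$, there are $t_n\to\infty$ with $t_nD(t_n)\to0$. Along a subsequence, $f(t_n)$ converges in $\ell_1$. The limit has a finite first moment and satisfies every detailed balance relation. It is therefore some $f^\phi$ with $\phi\in[\phi_-,\phi_+]$; see [21, §5].

Suppose $\phi<\phi_+$. For large $k$ and $n$, we have $z\pi_{k+1}/\pi_k\le\vartheta^2<1$. Solving the recursion in (7.1) gives

$$
\sqrt{f_k(t_n)}\le C\vartheta^k+e_k\quad(k\ge0),\qquad\sum e_k^2\le CD(t_n).
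$$

Hence

$$
\sum_{R<k\le C_1t_n}kf_k(t_n)\le C\sum_{k>R}k\vartheta^{2k}+CC_1t_nD(t_n).
$$

Also, $f(t)$ is the law of a nearest-neighbour chain with bounded rates. Its displacement is dominated by a Poisson process, so $\sum_{|k|>C_1t}|k|f_k(t)\to0$ for large $C_1$. Thus no charge is lost at $+\infty$ along $t_n$. In the same way, none is lost at $-\infty$ if $\phi>\phi_-$.

It follows that $Q$ equals the charge of $f^\phi$ if $\phi$ is interior, that $Q\ge Q_+$ if $\phi=\phi_+$, and that $Q\le Q_-$ if $\phi=\phi_-$. In every case $f^\phi=\pi$.

Each term of $F(t_n)$ tends to zero and is at most $f_k|\log\pi_k|+\pi_k$. On a side where $\phi\ne\phi_\pm$, we have $|\log\pi_k|=O(|k|)$ and uniformly small first-moment tails. On a side where $\phi=\phi_\pm$, we have $|\log\pi_k|=o(|k|)$. So $F(t_n)\to0$, and monotonicity gives $F(t)\to0$.

Finally, $\delta|k|f_k\le\pi_k\Psi(f_k/\pi_k)+\pi_ke^{\delta|k|}$. Hence $\sum|k||f_k-\pi_k|\to0$ on each half-line where $\pi$ decays exponentially. There is at least one such half-line. By conservation of charge, convergence on the other holds exactly when $\pi$ has charge $Q$. ∎

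### 7.2 An algebraic rate

From now on we are in the setting of Theorem 1 or Theorem 2(b). Let $m>0$ be the excess mass or charge. For (BD), put $z=c_1$ and $u=c_1-1$. For (CE), put $\alpha=0$ and $a_k=1$, and keep $z$ from (7.1). In both cases $z\to1$.

We first record some moment bounds. Testing with truncations of $\exp(\frac12\theta(1+e^{-t})|k|)$ shows that $\sum e^{\theta|k|/2}c_k(t)$ is finite at all times, since $\alpha<1$. For (CE), this sum is at most $Ce^{Ct}$.

The second moment $m_2=\sum k^2c_k$ satisfies $\dot m_2\le C$ for (CE). For (BD), it satisfies $\dot m_2=2\sum kJ_k\le C|u|m_2^\alpha+C$. Thus

$$
m_2^{1-\alpha}=O(t),\qquad\text{and}\quad m_2^{1-\alpha}=o(t)\ \text{ if }\alpha>0. \tag{7.2}
$$

We also use Hölder's inequality, for nonnegative sequences on $\mathbb N$ and $\beta<1$:

$$
\sum k^\beta x_k\ge\Big(\sum kx_k\Big)^{2-\beta}\Big(\sum k^2x_k\Big)^{\beta-1}. \tag{7.3}
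$$

**Lemma 7.1.** $F(t)=O(t^{-\varepsilon})$ for some $\varepsilon>0$.

*Proof.* Let $d=\sqrt D+e^{-t}$. We claim that, for large $t$,

$$
F\le C(td^2+d^{\gamma/8}). \tag{7.4}
$$

Since $F$ is bounded, we may assume that $d$ is small. Put $K=d^{-1/8}$, $\zeta=|z-1|$ and $y_k=\sqrt{a_kc_k}$. Statements about $k\le0$ concern only (CE).

The dissipation bound gives $y_{k+1}=\vartheta_ky_k+e_k$ with $\|e\|_2\le Cd$. Here

$$
\vartheta_k^2=\frac{z}{1+q(k+1)^{-\gamma}}\quad(k\ge0),\qquad \vartheta_k^2\ge z(1+\sigma)\quad(k<0).
$$

Define

$$
k_*=\sup\{k\ge1:z\le1+qk^{-\gamma}\},\qquad p_k=\frac{c_1}{\pi_1}z^{k-1}\pi_k\mathbf 1_{\{k\le k_*\}}.
$$

Then $k_*\ge c\zeta^{-1/\gamma}$. For $1\le k\le k_*$ we have $z^k\le e^{qk^{1-\gamma}}$, whereas $\log\pi_k\sim-qk^{1-\gamma}/(1-\gamma)$. On the negative side, $\pi$ decays exponentially. Hence $p_k\le Ce^{-c|k|^{1-\gamma}}$.

The sequence $\sqrt{a_kp_k}$ solves the recursion without errors up to $k_*$, and agrees with $y$ at $k=1$. This gives three estimates.

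- For $1\le k\le\min(K,k_*)$, upward iteration gives $|y_k-\sqrt{a_kp_k}|\le C\sqrt K\,d$.
- For $k_*<k\le K$, choose $j\in[1/d,2/d]$ with $jc_j\le Cd$. Downward iteration gives $y_k\le y_j+C\sqrt j\,d\le C\sqrt d$.
- Downward iteration from $k=1$ gives $\sum_{k\le0}(y_k-\sqrt{p_k})^2\le Cd^2$.

In particular, $|c_k-p_k|\le C\sqrt d$ for $|k|\le K$.

We also have $|c_1/\pi_1-1|\le C(\zeta+1/K)$. This is immediate for (BD). For (CE), it follows from $\sum p_k=1+O(1/K)$ and $\sum_{k\le k_*}z^{k-1}\pi_k=1+O(\zeta)$. Using $\Psi(e^x)\le x^2\max(1,e^x)$, we obtain

$$
\sum\pi_k\Psi(p_k/\pi_k)\le C(\zeta+1/K)^2,\qquad\sum|k||p_k-\pi_k|\le C(\zeta+1/K).
$$

Since $x\log x$ is locally $\frac12$-Hölder, the indices $|k|\le K$ contribute at most $C(\zeta^2+1/K)$ to $F$. The indices $k>K$ contribute at most $\sum_{k>K}(Ck^{1-\gamma}c_k+\pi_k)\le CK^{-\gamma}$. For $-C_1t\le k<-K$, the third estimate above bounds the contribution by $C(d+td^2)$. The exponential moment bounds the rest by $Cd$, for large $C_1$. Thus

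$$
F\le C(\zeta^2+td^2+K^{-\gamma}). \tag{7.5}
$$

By the conservation law and the comparison with $p$, we have $\sum_{k>K}kc_k\ge m/2$. Then (7.2) and (7.3) give $Y^2:=\sum_{k>K}y_k^2\ge c/t$.

Suppose $\zeta\ge2qK^{-\gamma}$. If $z>1$, then $\vartheta_k\ge1+c\zeta$ for $k>K$, so $(1+c\zeta)Y\le Y+Cd$. If $z<1$, then $k_*=\infty$ and $\vartheta_k\le1-\zeta/2$ for $k\ge1$. In that case $\zeta\|y-\sqrt{ap}\|_{\ell_2(\mathbb N)}\le Cd$, while $\sum_{k>K}a_kp_k\le Cd^2$. Either way $\zeta Y\le Cd$, so $\zeta^2\le Ctd^2$. With (7.5), this proves (7.4).

Choose $s\in[t,2t]$ with $D(s)\le(F(t)-F(2t))/t$. By (7.4),

$$
F(2t)\le F(s)\le C\big(F(t)-F(2t)\big)+Ct^{-\gamma/16}.
$$

Hence $F(2t)\le\frac{C}{C+1}F(t)+Ct^{-\gamma/16}$. Dyadic iteration proves the lemma. ∎

### 7.3 Eventual supersaturation

**Lemma 7.2.** For (BD) with $\alpha>0$, we have $u\ge0$ for large $t$.

*Proof.* By Lemma 7.1, $u=O(t^{-\varepsilon})$ for some $\varepsilon>0$. Let $h_k=c_k-\pi_k$; all sums below run over $k\ge2$. We have

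$$
J_k=A_kh_k+a_k\pi_ku-b_{k+1}h_{k+1}.
$$

So $(h_k)_{k\ge2}$ solves (2.1), killed at $1$, with a source $n_ku$, where

$$
n_k=(b_k-a_k)\pi_k+A_1\mathbf 1_{\{k=2\}}\ge0 .
$$

Conservation of mass gives

$$
\dot u=\sum\mu_kh_k-u\sum kn_k,\qquad\mu_k=k^\alpha(qk^{-\gamma}-u)+b_2\mathbf 1_{\{k=2\}}. \tag{7.6}
$$

The off-diagonal coefficients in (2.1) are nonnegative. Hence, for $\varphi\ge0$ of polynomial growth with $\varphi_1=0$, and for almost every $t$,

$$
\frac d{dt}\sum\varphi_kh_k^-\le\sum(\mathcal L\varphi)_kh_k^-+u^-\sum\varphi_kn_k .
$$

Put $E=u^-+\sum kh_k^-$ and $E_2=\sum\chi_kh_k^-$, with $\chi$ from (4.1). When $u<0$, we get $\dot E\le-\sum\mu_kh_k^+$. When $u\ge0$, we get $\dot E\le-\sum\mu_kh_k^-$.

For large $t$ and $k\le t^\varepsilon$, we have $\mu_k\ge0$ and $\mathcal L\chi_k\le-k$. Larger $k$ contribute $O(t^{-\infty})$, because $h_k^-\le\pi_k$. Therefore

$$
\dot E\le-u^-\sum k^\alpha h_k^++O(t^{-\infty}),\qquad\dot E_2\le-E+Cu^-+O(t^{-\infty}).
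$$

Splitting the sum at $k=t^{1/6}$ also gives $E_2\le Ct^{1/2}E+O(t^{-\infty})$.

Since $\sum kh_k^+\ge m/2$, (7.2) and (7.3) give

$$
t\sum k^\alpha h_k^+\to\infty,\qquad\sum k^{\alpha-\gamma}h_k^+\ge t^{-C}.
$$

For any fixed $B>0$, the function $Z=E+BE_2/t$ thus satisfies $\dot Z\le-BZ/(2t)+O(t^{-\infty})$ for large $t$. As $B$ is arbitrary, $E=O(t^{-\infty})$.

At every sufficiently late time with $u\le0$, (7.6) now gives $\dot u\ge qt^{-C}-CE\ge\frac q2t^{-C}$. Since $u^-\le E$, the function $u$ cannot stay negative throughout a late unit interval. It also cannot cross zero downwards. ∎

### 7.4 Proofs of Theorems 1 and 2(b)

Shift time slightly so that the solution is positive.

For (BD), equation (2.1) holds with $u=c_1-1$. Lemmas 7.1 and 7.2 give (H1). The moment bounds give (H2). Conservation of mass and $c_k\to\pi_k$ give (H3), with $m=\rho-\rho_s$. Theorem 3, applied to $\varphi-\varphi(0)$, proves Theorem 1.

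For (CE), the birth and death rates at $k\ge1$ are $\mathcal A$ and $b_k\mathcal B$, where

$$
\mathcal A=\sum_lb_lf_l,\qquad\mathcal B=\sum_lb_{-l}(1+\sigma\mathbf 1_{\{l<0\}})f_l .
$$

The critical equilibrium satisfies $b_l\pi_l=\pi_{l-1}$ for $l\ge1$, and $(1+\sigma)b_{-l}\pi_l=\pi_{l+1}$ for $l<0$. Hence $\mathcal A=\mathcal B=1+\pi_0$ at $f=\pi$. By Lemma 7.1 and Pinsker's inequality, both quantities converge to this value at an algebraic rate.

In the time variable $\int_0^t\mathcal B\sim(1+\pi_0)t$, the sequence $(f_k)_{k\ge1}$ solves (2.1) with $\alpha=0$ and $u=\mathcal A/\mathcal B-1$. Conditions (H1) and (H2) hold. The charge on the negative half-line converges by §7.1, so (H3) holds with $m=Q-Q_+$. Theorem 3 proves Theorem 2(b). ∎
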